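# Optimal Euclidean embeddings of quasiconformal trees, and linear models for dendrite Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$, a tree of bounded turning has a bi-Lipschitz embedding in $\mathbb R^n$ if and only if its Assouad dimension is less than $n$. The case $n=2$ answers a question of Kinneberg. Every doubling tree of bounded turning is quasisymmetric to a quasiconvex planar tree, which answers a question of Bonk and Meyer. As an application, we determine which Misiurewicz polynomials have an iterate that is quasisymmetrically conjugate, on the Julia set, to a planar piecewise linear map of constant slope.

## 1. Introduction

Eroğlu, Rohde and Solomyak [ERS] proved that certain self-similar dendrites in the plane are quasisymmetric copies of quadratic Julia sets. The quasisymmetry conjugates the polynomial to a piecewise linear map of constant slope. They asked which Julia sets arise from their family.

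A geometric problem lies behind this question. A postcritically finite dendrite Julia set carries natural metrics that the polynomial expands at a constant rate. When can such a metric tree be realized in the plane? We solve the realization problem for all trees of bounded turning and all target dimensions $n\ge2$, and then return to Julia sets.

### 1.1. Trees

A *tree* is a compact, connected, locally connected metric space $(T,\rho)$, not a point, in which any two points are joined by a unique arc $[x,y]$. It has *$B$-bounded turning* if $\operatorname{diam}[x,y]\le B\rho(x,y)$ for all $x,y$. It is *$(C,D)$-homogeneous* if, for $0<r\le R$, every $r$-separated set of diameter at most $R$ has at most $C(R/r)^D$ points. The *Assouad dimension* $\dim_A T$ is the infimum of the possible exponents $D$. A *quasiconformal tree* is a tree of bounded turning that is doubling, that is, has $\dim_A T<\infty$.

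The *branches* at $x$ are the components of $T\setminus\{x\}$. A *leaf* has one branch and a *branch point* has at least three. In a quasiconformal tree the number of branches at a point is bounded. A *cyclic ordering* of $T$ is a choice of cyclic order of the branches at each branch point. Every planar embedding induces one.

The best previous results are as follows.

- David, Eriksson-Bique and Vellis [DEV] embedded every quasiconformal tree bi-Lipschitzly in some Euclidean space, of dimension depending on the doubling and bounded turning constants. The geodesic case is due to Gupta, Krauthgamer and Lee [GKL].
- Herron and Meyer [HM], building on Rohde [Ro], showed that a bounded turning *circle* embeds bi-Lipschitzly in the plane exactly when its Assouad dimension is less than 2. Kinneberg asked whether dimension less than 2 suffices for trees ([Ki, Question 1]; see also [CIV]).
- Bonk and Meyer [BM1] proved that every quasiconformal tree is quasisymmetric to a geodesic tree. They asked whether it embeds quasisymmetrically in the plane, and whether the image can be quasiconvex with a John domain as complement [BM1, §10]. This was known for trees with uniformly separated branch points [CIV, IV]. The general question is recorded as open in [IV].

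**Theorem A.** *Let $n\ge2$. A tree $T$ of bounded turning has a bi-Lipschitz embedding in $\mathbb R^n$ if and only if $\dim_A T<n$.*

*If $T$ has $B$-bounded turning and is $(C,D)$-homogeneous with $D<n$, the bi-Lipschitz constant depends only on $B,C,D,n$. For $n=2$, the embedding can be chosen to induce any prescribed cyclic ordering.*

**Theorem B.** *Let $T$ be a quasiconformal tree with a cyclic ordering, and let $t>1$. There is a quasisymmetric embedding $f:T\to\mathbb C$ inducing this ordering such that $f(T)$ is quasiconvex, $\dim_H f(T)\le t$, and $\widehat{\mathbb C}\setminus f(T)$ is a John domain.*

Here *quasiconvex* means that each arc has length at most a constant times the distance between its endpoints.

Ioannidis and Vellis [IV] proved that a quasisymmetry between planar quasiconformal trees that preserves the cyclic ordering extends to a quasiconformal map of $\mathbb C$. Hence *every planar quasiconformal tree can be carried by a quasiconformal map of the plane onto a quasiconvex tree of Hausdorff dimension arbitrarily close to 1.* In [IV] this was obtained under uniform branch separation.

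### 1.2. Julia sets

Let $p$ be a *Misiurewicz polynomial* of degree $d\ge2$: all its finite critical points are strictly preperiodic. Its Julia set $J$ is a quasiconformal tree [DH, CJY].

A *linear model of slope $s>1$* for $p$ is a quasisymmetric embedding $\phi:J\to\mathbb C$ with the following property. There is a finite set $F\subset A=\phi(J)$ such that, on each component of $A\setminus F$, the map $q=\phi p\phi^{-1}$ has the form $z\mapsto az+b$ with $|a|=s$. The postcritically finite systems $(A_\lambda,q_\lambda)$ of [ERS] are linear models of slope $1/|\lambda|$. Earlier constructions start from particular self-similar sets; see the survey [Si].

Let $H\subset J$ be the Hubbard tree, spanned by the critical orbits. Its vertex set $V$ consists of these orbits and the branch points of $H$. For an edge $e$ of $H$, let $\nu_j(e)$ be the number of arcs into which $p^{-j}(V)$ divides $e$. This is a row sum of the $j$th power of the edge transition matrix. Put
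$$\Lambda(p)=\min_e\ \lim_{j\to\infty}\nu_j(e)^{1/j}.$$
Then $\log\Lambda(p)$ is at most the core entropy $h_{\rm top}(p|_H)$, with equality when the matrix is irreducible.

**Theorem C.** *Let $p$ be a Misiurewicz polynomial of degree $d$.*

1. *If $p^N$ has a linear model of slope $s^N$, then $\sqrt d<s\le\Lambda(p)$.*
2. *If $\sqrt d<s<\Lambda(p)$, then for every sufficiently large $N$, $p^N$ has a linear model of slope $s^N$ that preserves the cyclic ordering.*

*Thus some iterate of $p$ has a linear model if and only if $\Lambda(p)^2>d$.*

In the irreducible case, the condition says that the core entropy exceeds half of the full entropy $\log d$. The models in (2) are graph-directed self-similar sets with a single contraction ratio. By [IV], the conjugacies extend quasiconformally to $\mathbb C$.

For example, [ERS] shows that $z^2+i$ corresponds to no $A_\lambda$. Here $\Lambda^3=\Lambda+2$, so $\Lambda\approx1.521>\sqrt2$, and all high iterates have linear models. In contrast, the real band-merging polynomial $z^2-1.5436\ldots$ has core entropy $\frac12\log2$, so none of its iterates has one.

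We do not decide the endpoint $s=\Lambda(p)$, whether $N=1$ is always possible in (2), or which polynomials belong to the two-map family of [ERS].

### 1.3. The idea

A tree of diameter 1 splits into $O(r^{-D})$ pieces of diameter $r$. If $D<n$, they fit in a unit region of $\mathbb R^n$. The difficulty is to keep adjacent pieces adjacent.

We place most pieces without regard to adjacency, and reconnect them by stretching very short arcs of the tree by a large constant. A stretched arc is then kept straight until its diameter is again comparable to the current scale. Meanwhile, everything hanging from it is returned to its natural size. The stretching therefore does not accumulate.

Nested convex regions are familiar from snowflake constructions [Ro, HM]. Cutting at non-branch points and giving some pieces small weights are ideas from [BM1].

## 2. Nested lenses

Replacing $\rho(x,y)$ by $\operatorname{diam}[x,y]$ is a bi-Lipschitz change that gives 1-bounded turning. **In §§2–3, $T$ is $(C,D)$-homogeneous and has 1-bounded turning.** Thus $\rho(x,\cdot)$ is nondecreasing along arcs starting at $x$.

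A tree has only countably many branch points. By taking nearly equally spaced values of $\rho(x,\cdot)$, we obtain:

**(D)** An arc of diameter greater than $ma$ can be divided at non-branch points into $m$ arcs of diameter greater than $a$.

When $n=2$, fix a cyclic ordering of $T$. It cyclically orders each finite set of leaves of a subtree: three leaves are ordered like the branches containing them at the center of their tripod.

A *tile* is a subtree $X$ with a finite, possibly empty, set $P_X$ of its leaves, called *terminals*. To *subdivide* $X$, choose a finite set $Z$ of non-leaf points of $X$, the *cut points*. The *children* are the closures $Y$ of the components of $X\setminus Z$, with $P_Y=Y\cap(P_X\cup Z)$. Two children share at most one point, and an arc can leave a child only through a terminal.

Fix $0<\theta\le1/10$. The *standard lens* $\mathcal L\subset\mathbb R^2$ is the closed region between the two circular arcs from $0$ to $1$ that make angle $\theta$ with the segment $[0,1]$. In $\mathbb R^n$, rotate this region about the segment. A *lens* is the image of $\mathcal L$ under an orientation-preserving similarity. It has an *axis*, two *tips*, and a *length*, which is also its diameter. By strict convexity, a lens whose axis is a proper subsegment of the axis of $L$ lies in the interior of $L$, except possibly for a common tip.

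A *layout* of a subdivision consists of a lens $L_X$, a lens $L_Y$ for each child, and an injection $f:P_X\cup Z\to\mathbb R^n$, such that:

- **(L1)** $f(P_X)\subset\partial L_X$, $f(P_Y)\subset\partial L_Y$, and $L_Y\subset L_X$.
- **(L2)** Disjoint children have disjoint lenses. If $Y\cap Y'=\{z\}$, then $L_Y$ and $L_{Y'}$ lie in closed cones with vertex $f(z)$ that meet only at $f(z)$.

In particular, for $z\in P_X\cup Z$ we have $f(z)\in L_Y$ only if $z\in Y$. A planar layout is *ordered* if the terminals on the boundary of each lens, and the lenses around each cut point, occur in the prescribed cyclic order.

**Lemma 1.** *Suppose that $T$ is subdivided indefinitely, with a layout for each subdivision, consistently assigning one lens to each tile and one point to each terminal. Write the length of $L_X$ as $w_X\ell_X$, a weight times a size. Suppose that, for some $c>0$:*

*(a) $\operatorname{diam}X\le\ell_X/c$, and distinct terminals of $X$ are at least $c\ell_X$ apart;*

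*(b) each child $Y$ of $X$ satisfies $c\le\ell_Y/\ell_X\le\frac12$ and $c\le w_Y/w_X\le1$, with $w_Y=w_X$ if $Y$ contains a terminal of $X$;*

*(c) up to similarity, all the layouts belong to a finite list.*

*Then $f$ extends to a quasisymmetric embedding of $T$, with $f(X)\subset L_X$ and*
$$|f(x)-f(y)|\asymp w(x,y)\,\rho(x,y).\tag{1}$$
*Here $w(x,y)$ is the weight of the last tile containing both $x$ and $y$. The constants in (1) depend only on $c$ and the list. If $n=2$ and the layouts are ordered, then $f$ induces the prescribed ordering.*

*Proof.* A point that is never a terminal lies in a unique nested sequence of tiles. Map it to the intersection of their lenses. Then $f(X)\subset L_X$ for every tile.

Let $X$ be the last tile containing both $x$ and $y\ne x$, and choose children $Y\ni x$ and $Y'\ni y$.

If $y\in P_X$, then $f(y)\notin L_Y$, so (c) gives $|f(x)-f(y)|\asymp w_X\ell_X$. Since $y$ is a leaf of $X$, the arc $[y,x]$ contains a second terminal of $Y'$. Hence $\rho(x,y)\asymp\ell_X$, and (1) holds.

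If $Y\cap Y'=\emptyset$, the same two estimates hold, because the lenses are disjoint and $[x,y]$ contains two terminals of an intermediate child.

Finally, suppose that $Y\cap Y'=\{z\}$. By (L2) and (c),
$$|f(x)-f(y)|\asymp|f(x)-f(z)|+|f(z)-f(y)|.$$
All descendants of $Y$ containing $z$ have weight $w_Y\asymp w_X$, and likewise for $Y'$. By the first case, the right side is comparable to $w_X(\rho(x,z)+\rho(z,y))\asymp w_X\rho(x,y)$. This proves (1). In particular, $f$ is Lipschitz and injective.

For quasisymmetry, suppose that $x$ is never a terminal and $0<\rho(x,a)\le2\rho(x,b)$. We claim that $w(x,a)\lesssim w(x,b)$. Write $X_y$ for the last tile containing $x$ and $y$. The claim is clear unless $X_b$ is a descendant of $X_a$. In that case, $[x,a]$ contains a terminal $z$ of the child of $X_a$ containing $x$. Then
$$w_{X_z}\asymp w_{X_a},\qquad \ell_{X_z}\asymp\rho(x,z)\le2\rho(x,b)\lesssim\ell_{X_b}.$$
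So $X_b$ is at most boundedly many generations later than $X_z$, which proves the claim.

By (1) and continuity, $\rho(x,a)\le\rho(x,b)$ now implies $|f(x)-f(a)|\lesssim|f(x)-f(b)|$ for every $x$. For connected doubling spaces, this weak quasisymmetry implies quasisymmetry [He, Theorem 10.19].

In an ordered layout, the cyclic order at a cut point is correct by definition. At any other branch point, a sufficiently small tile $X$ containing it has terminals in all the branches. A tripod in $L_X$ with its leaves on $\partial L_X$ has the same cyclic order at its center as its leaves have on $\partial L_X$. So the order is correct there too. ∎

## 3. The subdivision step

In the next two lemmas, $X\subset T$ is a subtree of diameter at most 1. The constants depend only on $C$ and $D$.

**Lemma 2.** *There are $\kappa\in(0,1/12)$ and $C_1$ with the following property. Let $0<r\le1$, and let $P\subset X$ have at most two points in any ball of radius $r$. Then there are at most $C_1r^{-D}$ arcs $\alpha_i\subset X$ such that:*

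- *each has diameter $\kappa r$ and is at distance at least $2\kappa r$ from the others and from $P$;*
- *every arc in $X$ of diameter at least $r$ contains one of them.*

*Proof.* Put $R=r/6$ and choose a maximal $R$-separated set in $X$. For each ordered pair $u,v$ of its points with $4R\le\rho(u,v)\le8R$, call the arc
$$\{z\in[u,v]:R\le\rho(u,z)\le3R\}$$
a *zone*. There are $O(r^{-D})$ zones. Each is within distance $R$ of at most $M_0=M_0(C,D)$ other zones, and of at most two points of $P$.

Every arc $[x,y]$ of diameter $r$ contains a zone. Indeed, choose net points $u,v$ at distance less than $R$ from $x,y$ respectively. We have $[u,v]\subset[u,x]\cup[x,y]\cup[y,v]$, and the zone of $u,v$ misses the first and last of these arcs.

Choose one arc in each zone, successively. The 1-Lipschitz function $\rho(u,\cdot)$ maps the current zone monotonically onto $[R,3R]$. It maps the $2\kappa r$-neighborhoods of the nearby earlier arcs and points of $P$ into at most $M_0+2$ intervals of length $5\kappa r$. If $\kappa=1/(20(M_0+3))$, some subinterval of $[R,3R]$ of length $\kappa r$ misses them all. Its preimage in the zone contains the required arc. ∎

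**Lemma 3.** *Let $\alpha\subset X$ be an arc and $0<u\le\operatorname{diam}\alpha$. There is an arc $\beta$ in the interior of $\alpha$, with non-branch endpoints, such that $c_1u^{D+1}<\operatorname{diam}\beta\le u$, and every component of $X\setminus\alpha$ attached at a point of $\beta$ has diameter at most $u$.*

*Proof.* Each component of diameter greater than $u$ contains a point at distance greater than $u/2$ from its attaching point. Such points in different components are $u/2$-separated. So there are $j\le C(2/u)^D$ of these components. Their attaching points divide $\alpha$ into at most $j+1$ open arcs, one of which has diameter at least $u/(j+1)$. Choose $\beta$ inside it. ∎

Let $\varepsilon\in(0,\kappa)$; it will be chosen last. A tile is *admissible of size $\ell$* if its diameter is at most $\ell$ and its terminals are pairwise at least $\kappa\ell$ apart, with one exception. It may have one designated pair of terminals, its *poles*, whose distance need only exceed $\varepsilon\ell$.

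An admissible tile has at most $M=\lfloor C\kappa^{-D}\rfloor+1$ terminals. This bound does not depend on $\varepsilon$.

Fix $2M+2$ *ports* on $\partial\mathcal L$: the two tips, and $M$ further points on each of the two circular arcs. Other lenses receive ports by similarity. A *mounting* of a tile in a lens is an injection of its terminals into the ports that sends poles to tips and, if $n=2$, preserves cyclic order. Any assignment of the poles to the two tips extends to a mounting. If there are no poles, so does any assignment of one terminal to a tip.

**Proposition 4.** *Given $C,D,n,\theta$, there are $\tau\in(0,1]$, $c>0$ and a finite list of layouts such that the following holds for all sufficiently small $\varepsilon$.*

*Every admissible tile $X$ of size 1, mounted in $\mathcal L$, has a subdivision with a layout from the list that extends the mounting and is ordered if $n=2$. Each child $Y$ is admissible of some size $\ell_Y\in[c,\frac12]$ and is mounted in $L_Y$. The length of $L_Y$ is $\ell_Y$ or $\tau\ell_Y$, and it is $\ell_Y$ if $Y$ contains a terminal of $X$.*

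*In addition, one can arrange either of the following:*

*(i) $\tau=1$, provided that $D<n$;*

*(ii) $\sum_Y(\operatorname{length}L_Y)^t\le1$, for a prescribed $t>1$.*

*Proof.* We choose constants in the order $k,\tau,m,u,\varepsilon$.

**Step 1: reserve space.** Let $k>3/\kappa$ be a large integer. Divide the axis of $\mathcal L$ into $k$ equal segments, and call the lenses on them the *axial chain*.

For $r\in\{k^{-1},k^{-2}\}$, the *boundary lens* at a port is the lens of length $r$ with a tip at that port and axis pointing inward. At a side port it points along the normal, and at a tip along the axis of $\mathcal L$.

For large $k$, the boundary lenses are pairwise disjoint and lie in the interior of $\mathcal L$, apart from their ports. Those at side ports miss the axial chain. Moreover, two fixed balls in the interior of $\mathcal L$, one on each side of the axis, miss all these lenses.

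**Step 2: cut the tile.** There are two cases.

- *Case I:* all terminals are at least $\kappa/k$ apart. Put $r=k^{-2}$. The terminals are then more than $3r$ apart.
- *Case II:* the poles $a,b$ satisfy $\rho(a,b)<\kappa/k$. Put $r=k^{-1}$. All other pairs of terminals are more than $3r$ apart.

Apply Lemma 2 with $P=P_X$, obtaining $j\le C_1r^{-D}$ arcs $\alpha_i$. Let $m\in\mathbb N$ and $u\le\kappa k^{-2}/3$ be parameters, to be fixed in Step 5. Take $\beta_i\subset\alpha_i$ from Lemma 3. By (D), divide $\beta_i$ into $m$ arcs of diameter greater than $c_1u^{D+1}/m$, and cut $X$ at their $m+1$ endpoints.

The part of $X$ between two consecutive cuts has diameter at most $3u\le\kappa r$, so it misses $P_X$ and the other arcs $\alpha_{i'}$. It is therefore a child with exactly two terminals. Call it a *link*, and call the $m$ links along $\beta_i$ a *wire*.

Call the other $j+1$ pieces *hubs*. A hub contains no $\alpha_i$, so its diameter is less than $r$. Its terminals are points of $P_X$ and ends of wires, at most one from each wire. They are at least $2\kappa r$ apart, except for $a,b$ in Case II. With that exception, each hub is admissible of size $r$ without poles and contains at most one point of $P_X$.

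In Case II, the arc $[a,b]$ has diameter less than $\kappa r$. It thus lies in a single hub, whose other terminals are at distance greater than $\kappa r$ from $[a,b]$. Since $\rho(a,b)>\varepsilon$, (D) divides $[a,b]$ into $k$ arcs of diameter greater than $\varepsilon/k=\varepsilon r$. Cut this hub at the division points, replacing it by $k$ *axial pieces*. Take the endpoints of the $k$ arcs as their poles. Each axial piece is admissible of size $r$, **with the same $\varepsilon$**.

**Step 3: place everything except the wires.** Mount the axial pieces, in order, in the axial chain. Mount each remaining hub that contains a point of $P_X$ in the boundary lens at the corresponding port, with that point at the port.

Call the other hubs *free*. Mount them in disjoint lenses of length $\tau r$ inside the two reserved balls. In planar Case II, use the ball on the side of $[a,b]$ to which the hub is attached, according to the cyclic ordering.

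Each ball has room for $\gtrsim(\tau r)^{-n}$ such lenses, and there are at most $C_1r^{-D}+1$ free hubs. If $D<n$, the placement is possible with $\tau=1$ once $k$ is large. For arbitrary $D$, it is possible once $\tau$ is small in terms of $k$.

**Step 4: route the wires.** For each wire we need an arc joining the ports assigned to its ends. These arcs must be disjoint, lie in the interior of $\mathcal L$, and meet the placed lenses only at their endpoints.

For $n\ge3$, the complement of the placed lenses in the interior of $\mathcal L$ is connected, and general position gives the arcs.

For $n=2$, embed the finite tree spanned by $P_X$ and the cut points in a closed disk $\Delta$, respecting the cyclic ordering, so that it meets $\partial\Delta$ exactly in $P_X$. Thicken its part in each hub or axial piece to a closed disk with the terminals of that piece on its boundary. The wires are now disjoint arcs between these disks.

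There is an orientation-preserving homeomorphism $\Delta\to\mathcal L$ taking the disks to the chosen lenses and the terminals to their ports. First define it on $\partial\Delta$ and the disks of the non-free pieces. This is possible because all mountings preserve cyclic order. The complement of these sets is one open disk in Case I and two open disks in Case II, and the map extends over it. Then move the free disks into place. Here we use that, in an open disk, any two labelled families of equally many disjoint closed disks, with boundary markings in matching cyclic orders, are related by a compactly supported homeomorphism. The images of the wires are the required arcs.

In every dimension, choose the arcs smooth, and straight near their ends. They should leave each lens along the outward normal, or along the extended axis at a tip.

**Step 5: fix the remaining constants.** Steps 3 and 4 use only the following *pattern*: the case, the incidence tree of hubs, axial pieces and wires with its cyclic orders, and the location and mounting of $P_X$. The number of pieces is bounded in terms of $k$. So all patterns belong to a finite set **independent of $m,u,\varepsilon$**. Make the choices of Steps 3 and 4 once for each possible pattern.

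Divide each of the finitely many smooth arcs into $m$ parts of equal length, and put a lens on each chord. For sufficiently large $m$, these lenses together with those of Step 3 satisfy (L1) and (L2), and all chords have length at most $\frac12$. Fix such an $m$. Let $h$ be the shortest chord length over all patterns, and take
$$u=\tfrac13\min(h,\kappa k^{-2}),\qquad \varepsilon\le c_1u^{D+1}/m.$$
Give each link the size of its chord, and declare its two terminals to be poles. Its diameter is at most $3u\le h$, and its poles are more than $\varepsilon$ apart. It is therefore admissible, and it is mounted in the lens on its chord. This completes the layout and proves (i).

For (ii), the sum is at most
$$k^{1-t}+Mk^{-t}+(C_1k^{2D}+1)\tau^t+O_{k,\tau}(m^{1-t}).$$
Choose $k$, then $\tau$, then $m$ so that this is at most 1. ∎

## 4. Proofs of Theorems A and B

Normalize $\operatorname{diam}T=1$. With no terminals, $T$ is admissible of size 1. Apply Proposition 4 repeatedly, rescaling each tile and its lens. The resulting hierarchy satisfies the hypotheses of Lemma 1, with weights that are powers of $\tau$.

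**Sufficiency in Theorem A.** If $D<n$, take $\tau=1$. All weights equal 1, so (1) says that $f$ is bi-Lipschitz. The constants and the cyclic ordering are as asserted.

Starting instead with one terminal or two poles gives a version needed later.

**Corollary 5.** *Let $X$ be a cyclically ordered, $(C,D)$-homogeneous tree with 1-bounded turning, $D<2$ and $\operatorname{diam}X\le1$. Mark one leaf, or two leaves at distance at least $\delta$. Then $X$ has a bi-Lipschitz embedding in the planar lens $\mathcal L$ that induces the ordering and sends the marked leaves to tips. The constant depends only on $C,D,\theta,\delta$.*

**Necessity in Theorem A.** Bounded turning and Assouad dimension are bi-Lipschitz invariant. So let $A\subset\mathbb R^n$ be a tree of $B$-bounded turning, and put $\eta=1/(100B)$.

Suppose that every point of some circle of radius $R$ is within $\eta R$ of $A$. Choose $x,y\in A$ within $\eta R$ of two antipodal points. Follow either semicircle in steps of length at most $\eta R$, and join nearby points of $A$ by arcs. This gives a continuum in $A$ that contains $x,y$ and lies within $4B\eta R=R/25$ of that semicircle.

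Both continua contain $[x,y]$. But the two neighborhoods intersect only inside two disjoint small balls about the antipodal points, a contradiction.

Hence every ball of radius $2R$ contains a ball of radius $\eta R$ missing $A$. Thus $A$ is porous, and porous subsets of $\mathbb R^n$ have Assouad dimension less than $n$ [Lu]. ∎

**Proof of Theorem B.** By [BM1], we may assume that $T$ is geodesic and doubling. Use Proposition 4(ii) with $n=2$. Lemma 1 gives a quasisymmetric embedding with the prescribed ordering.

The lenses of each generation cover $f(T)$, and the $t$th powers of their diameters sum to at most 1. So $\dim_H f(T)\le t$.

For distinct $x',y'\in[x,y]$ we have $w(x',y')\le w(x,y)$. Since $T$ is geodesic, (1) gives
$$\operatorname{length}f([x,y])\lesssim w(x,y)\rho(x,y)\asymp|f(x)-f(y)|.$$
Thus $f(T)$ is quasiconvex. The complement of a planar tree of bounded turning is a John domain [NV, Theorem 4.5]. ∎

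## 5. Proof of Theorem C

We now work in the plane, and $n$ denotes a level. Put $V_n=p^{-n}(V)$ and $H_n=p^{-n}(H)$. We use the following standard facts about Misiurewicz polynomials [DH, CJY].

- The sets $V_n$ increase with $n$. The set $H_n$ is a finite tree with vertex set $V_n$. Its edges, the *$n$-edges*, map homeomorphically under $p^n$ onto edges of $H$.
- For disks $U$ of sufficiently small radius centered on $J$, the components of $p^{-n}(U)$ are simply connected and map to $U$ with degree at most a constant $d_0$. Their diameters tend to zero uniformly as $n\to\infty$.

For a finite set $W\subset J$, a *$W$-cell* is the closure of a component of $J\setminus W$. Its terminals are its points in $W$. If $V\subset W\subset H$, each $W$-cell has one or two terminals, because $W$ contains the branch points of $H$. Moreover, $p^n$ maps each $p^{-n}(W)$-cell homeomorphically onto a $W$-cell, preserving terminals and cyclic orders, because $W$ contains the critical values of $p^n$.

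We call $V_n$-cells simply *$n$-cells*. Their diameters tend to zero uniformly. Let $v\ge2$ bound the number of branches at any point of $J$.

### 5.1. Necessity

Let $q=\phi p^N\phi^{-1}$ be a linear model of slope $s^N$ on $A=\phi(J)$, with exceptional set $F$.

Let $e$ be an edge of $H$. At most $n|F|\nu_{nN}(e)$ points of $\phi(e)$ are mapped into $F$ by one of $q^0,\ldots,q^{n-1}$. On each complementary arc, $q^n$ is a similarity of ratio $s^{nN}$. Hence
$$\operatorname{diam}\phi(e)\le\bigl(1+n|F|\nu_{nN}(e)\bigr)s^{-nN}\operatorname{diam}A.$$
Letting $n\to\infty$ and minimizing over $e$ gives $s\le\Lambda(p)$.

Quasisymmetries preserve bounded turning. By Theorem A, $A$ is therefore homogeneous with some exponent $D<2$. Choose an arc $\beta\subset A$ of diameter $\gtrsim1/n$ that avoids $\phi(V)\cup\bigcup_{i=1}^nq^i(F)$. Its preimage under $q^n$ consists of $d^{nN}$ disjoint arcs, each similar to $\beta$ with ratio $s^{-nN}$.

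Lemma 2, applied in the diameter metric with $P=\emptyset$, shows that $A$ contains only $O(r^{-D})$ disjoint arcs of diameter at least $r$. Thus $d^{nN}\lesssim(ns^{nN})^D$, and $d\le s^D<s^2$. This proves part (1).

### 5.2. Metrics of constant expansion

For part (2), fix $\sqrt d<s_0<s<s_1<\Lambda(p)$. For $\sigma\in[s_0,s_1]$, define
$$\rho_\sigma(x,y)=\inf\sum_i\sigma^{-n_i},$$
where the infimum is over finite covers of $[x,y]$ by cells of levels $n_i$. These are visual metrics in the spirit of [HP, BM2]. We prove the properties we need.

**Lemma 6.** *The space $(J,\rho_\sigma)$ is a tree with 1-bounded turning, and the identity from Euclidean $J$ onto it is quasisymmetric. With constants independent of $\sigma$:*

- *$n$-cells have diameter at most $\sigma^{-n}$, and distinct points of $V_n$ are at least $c\sigma^{-n}$ apart;*
- *the space is $(C,D)$-homogeneous with $D=\log d/\log s_0<2$.*

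*Proof.* The triangle inequality, monotonicity along arcs, and the upper bound for cells follow from the definition.

Choose $j$ with $\nu_j(e)\ge s_1^j$ for all $e$. Put unit mass on an $n$-edge, divide it equally among the $(n+j)$-edges in it, and continue in steps of $j$ levels. The resulting measure has no atoms. For $i\ge0$, an $(n+i)$-cell meets the edge in at most a point or one $(n+i)$-edge, so its mass is at most $s_1^j\sigma^{-i}$. This bound is trivial for $i<0$. Hence the endpoints of the edge are at distance at least $c\sigma^{-n}$, with $c=s_1^{-j}$.

For $x\ne y$, let $n(x,y)$ be the least $n$ such that $[x,y]$ contains an $n$-edge. It is finite because cells shrink. An arc containing no $n$-edge is covered by two $n$-cells, so
$$\rho_\sigma(x,y)\asymp\sigma^{-n(x,y)}.\tag{2}$$
In particular, $\rho_\sigma$ is a metric giving the usual topology.

A set of diameter less than $c\sigma^{-n}$ spans a subtree of the same diameter. That subtree contains at most one point of $V_n$, so it lies in at most $v$ cells of level $n$. Each of these contains $O(d^i)$ cells of level $n+i$. This gives homogeneity.

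For quasisymmetry we pass to large scale, as in [ERS]. Suppose that $0<|x-a|\le|x-b|$. Put $E=[x,a]$, $E'=[x,b]$ and $n=n(x,a)$. In the Euclidean metric, $\operatorname{diam}E\le B\operatorname{diam}E'$.

Since $p^n(E)$ contains an edge of $H$, it is not contained in the disk $U$ of a fixed small radius $\delta$ about $p^n(x)$. Let $U'$ be the component of $p^{-n}(U)$ containing $x$. If $\operatorname{diam}p^n(E')<\delta'<\delta$, the annulus $U'\setminus E'$ has modulus at least $(2\pi d_0)^{-1}\log(\delta/\delta')$. For a sufficiently small constant $\delta'$, this forces $U'$ to contain the disk of radius $2B\operatorname{diam}E'$ about $x$. Then $E\subset U'$, a contradiction.

So $\operatorname{diam}p^n(E')\ge\delta'$, and $p^n(E')$ contains two points of $V_i$ for a fixed $i$. Therefore $n(x,b)\le n+i$, and (2) gives $\rho_\sigma(x,a)\lesssim\rho_\sigma(x,b)$. Apply [He, Theorem 10.19]. ∎

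Theorem A now places $(J,\rho_\sigma)$ in the plane. The remaining task is to make the self-similarity exact.

### 5.3. Drawings with equal segments

Fix $\gamma=1/v$, the lens angle $\theta=\gamma/(10v)$, and $\omega=\theta/10$.

A *$K$-drawing* of a finite cyclically ordered tree is a polygonal embedding that induces the ordering and has the following properties:

- each edge consists of at most $K$ segments, with lengths in $[1/K,K]$;
- adjacent segments make angles at least $\gamma$;
- nonadjacent segments are at least $1/K$ apart.

A drawing with one or two marked leaves *fits* a lens $L$ if it lies in $L$, the marked leaves are at tips, and their segments lie on the axis. We also require all other segments, and the other endpoints of these segments, to be at distance at least $1/K$ from $\partial L$.

**Lemma 7.** *There is $K$ such that, for every $\sigma\in[s_0,s_1]$, every 0-cell $X$ and all large $n$, the tree $H_n\cap X$ has a $K$-drawing that fits a lens $L$ of length $\sigma^n$. The marked leaves are the terminals of $X$.*

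*Proof.* For large $n$, the tree $G=H_n\cap X$ is nondegenerate. Apply Corollary 5 to $(X,\rho_\sigma)$ with lens angle $\theta/2$, and dilate by $\sigma^n$. If $X$ has one terminal, dilate by $\sigma^n/2$ about that tip instead. Identify $G$ with its image in $L$.

With uniform constants, $G$ has bounded turning and its edges have diameter $\asymp1$. Vertices are at distance $\gtrsim1$ from nonincident edges. A point of an edge at distance $u$ from the vertex set is at distance $\gtrsim u$ from the other edges. Because we used a thinner lens, the distance from a point of $G$ to $\partial L$ is comparable to its distance from the marked tips.

Choose a small constant $\delta$, and then a square grid of much smaller constant mesh $\eta$ having the axis as a grid line. Around each vertex $z$ take a square $Q_z$ of side about $\delta$, made of grid cells and centered within $\eta$ of $z$.

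On each edge $[z,z']$, keep the subarc from its last point in $Q_z$ to its next point in $Q_{z'}$. These subarcs are at distance $\gtrsim\delta$ from each other and from $\partial L$.

Their endpoints on $\partial Q_z$ occur in the cyclic order of the edges at $z$. Indeed, by bounded turning the discarded initial arcs stay within $O(\delta)$ of $z$. Both orders therefore equal the order in which the edges first hit a circle about $z$ whose radius is small but much larger than $\delta$.

Replace each subarc by a simple grid path within $2\eta$ of it that avoids the interiors of the squares. Choose its endpoints on the two squares, within $2\eta$ of the old endpoints. These paths are disjoint, have boundedly many segments, and preserve the cyclic orders.

Inside each $Q_z$, join the endpoints to the center by a polygonal star, keeping all angles at least $\gamma$. Only finitely many configurations of endpoints occur, so we fix one star for each. At a marked tip, instead follow the axis to a grid point at distance about $\delta/4$, and then follow grid lines vertically and horizontally to the single endpoint. The result is a fitting $K$-drawing, with $K$ uniform. ∎

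Fix a polygonal drawing of $H$ with angles at least $\gamma$. Enlarge $K$ so that it too is a $K$-drawing.

**Lemma 8.** *There are $m\in\mathbb N$ and $h>0$, depending only on $K$ and $\gamma$, with the following property. Every $K$-drawing can be modified away from its vertices so that each edge consists of exactly $m$ segments of length exactly $h$. Adjacent segments make angles at least $\gamma$, and nonadjacent ones are at least $h\gamma/2$ apart. If the drawing fits $L$, each new segment lies in $L$, either on the axis or at distance at least $h$ from $\partial L$.*

*Proof.* About the midpoint of each old segment, reserve a disk of radius $R=\gamma/(100K)$. Even when doubled, these disks are disjoint and miss the other segments.

Take $m$ large and $h=3K^2/m$. Distribute the $m$ new segments of an edge among its old segments so that each receives a number $j$ with $jh\ge2K$.

Consider an old segment of length $xh$. Choose an integer $i\equiv j\pmod2$ with $18<x-i\le20$. Lay $i$ new segments along it, leaving one gap of length $(x-i)h$ in the reserved disk. Bridge the gap with the two equal sides of a possibly degenerate isosceles triangle, each side made of ten new segments.

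It remains to add $j-i-20$ segments, a nonnegative even number less than $m$. Add them as rectangular teeth of width $h$ in the reserved disk, with heights and spacings that are multiples of $h$. A tooth of height $yh$ adds $2y$ segments. There is room to add any even number up to a constant times $(R/h)^2$, which exceeds $m$ when $m$ is large.

The new angles are at least $\pi/2$. Near an old corner, nonadjacent segments are at least $h\sin\gamma\ge h\gamma/2$ apart. The remaining assertions hold once $h$ is small. ∎

Put a lens on each new segment. Since $\theta=\gamma/(10v)$, these lenses satisfy (L2). At each segment endpoint other than a marked tip, we can add up to $v$ lenses of length $\omega h$, with a tip at that point and in any prescribed cyclic positions, while retaining (L2). If the drawing fits $L$, all these lenses lie in $L$. Near a tip, this follows from $\omega<\sin(\theta/2)$.

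### 5.4. Construction of the model

Choose $n_0$ so that every edge of $H$ contains at least $m-1$ points of $V_{n_0}$ in its interior. Form $W$ by adding to $V$ exactly $m-1$ such points from each edge, and put $W_n=p^{-n}(W)$. Then $W_n$ divides every $n$-edge into exactly $m$ arcs.

For a $W_n$-cell $Y$, put $b(Y)=1$ if it has two terminals and $b(Y)=\omega$ if it has one. In all the layouts below, terminals are placed at tips and cyclic orders are respected.

Apply Lemmas 7 and 8. Assign two-terminal cells to the lenses on the segments, and one-terminal cells to the added short lenses. Rescaling and letting $\sigma$ vary gives:

**(∗)** For every 0-cell $X$, all large $n$, and every $u\in[hs_1^{-n},hs_0^{-n}]$, the subdivision of $X$ into $W_n$-cells has a layout in $\mathcal L$ in which each cell $Y$ has a lens of length $b(Y)u$.

Applying Lemma 8 to the fixed drawing of $H$, and rescaling, similarly gives an *initial layout* of the $W$-cells of $J$. It has lenses of lengths $b(Y)$, inside some large lens.

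Now let $Y$ be a $W$-cell. It is a union of $n_0$-cells, since $W\subset V_{n_0}$. Fix any layout of this subdivision in a lens of length $b(Y)$. To obtain one, put the cells between the two terminals along the axis; if there is one terminal, put its cell on the first half of the axis. Then attach the remaining cells successively, in much smaller lenses and in the correct cyclic positions.

Let $X'$ be one of these $n_0$-cells, with a lens of length $a$. The map $p^{n_0}$ carries $X'$ and its $W_N$-cells onto a 0-cell and its $W_{N-n_0}$-cells. Only finitely many values of $a$ occur, and $s_0<s<s_1$. Hence, for all large $N$,
$$hs_1^{-(N-n_0)}\le s^{-N}/a\le hs_0^{-(N-n_0)}.$$
Insert into the lens of $X'$ the layout (∗) with $u=s^{-N}/a$. Doing so for every $X'$ proves:

**(∗∗)** For all large $N$, the subdivision of each $W$-cell $Y$ into $W_N$-cells $Y'$ has a layout in which $L_Y$ has length $b(Y)$ and $L_{Y'}$ has length $s^{-N}b(Y')$.

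Fix such an $N$, with $s^{-N}\le\omega/2$, and fix these finitely many layouts. Start with the initial layout and iterate. A $W_{iN}$-cell $Y$ is mapped by $p^{iN}$ onto a $W$-cell. Copy the layout (∗∗) of that $W$-cell into $L_Y$ by the unique orientation-preserving similarity that matches the lenses and terminals. Inductively, every $W_{iN}$-cell $Y$ has a lens of length $b(Y)s^{-iN}$.

Such a cell lies in an $iN$-cell, and its terminals belong to $V_{iN+n_0}$. By Lemma 6, the hierarchy satisfies Lemma 1 for the metric $\rho_s$, with all weights equal to 1. We obtain a bi-Lipschitz embedding $\phi:(J,\rho_s)\to\mathbb C$ that preserves the cyclic ordering. By Lemma 6 again, $\phi$ is quasisymmetric for the Euclidean metric on $J$.

Finally, let $Y'$ be a $W_N$-cell and $Y=p^N(Y')$. Let $S$ be the orientation-preserving similarity taking $L_{Y'}$ to $L_Y$ and matching the terminals according to $p^N$. Its ratio is $s^N$, since $b(Y')=b(Y)$. By construction, $S$ takes the lens of every descendant $Y''$ of $Y'$ to the lens of $p^N(Y'')$. Therefore
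$$\phi\circ p^N=S\circ\phi\quad\text{on }Y'.$$
So $\phi$ is a linear model of slope $s^N$ for $p^N$, with exceptional set $\phi(W_N)$. This proves Theorem C. ∎
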